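# Dehn surgery number is independent of Heegaard genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ and $s\ge1$ there are infinitely many hyperbolic integer homology spheres with Heegaard genus $g$ and Dehn surgery number $s$. In particular, surgery number is unbounded among 3-manifolds whose fundamental group has two generators and is normally generated by one element. We also construct an invariant of closed oriented 3-manifolds that is an unbounded quasimorphism of the Heegaard gluing map in every genus $g\ge 2$. It follows that the surgery number of a random 3-manifold of fixed genus tends to infinity. The gauge-theoretic input is a theorem of Daemi, Liu and Miller Eismeier.

## 1. Introduction

Every closed oriented 3-manifold $M$ has a Heegaard splitting and a surgery presentation. The *Dehn surgery number* $S_D(M)$ is the least number of components of a link in $S^3$ with a Dehn surgery yielding $M$. Allowing only integral surgeries defines $S(M)\ge S_D(M)$. We ask whether the Heegaard genus bounds these numbers.

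### Previous results

Reznikov conjectured that every genus $g$ Heegaard splitting has a gluing map $\delta_1^{m_1}\cdots\delta_N^{m_N}$, for Dehn twists $\delta_1,\dots,\delta_N$ depending only on $g$. This would give $S_D\le N+g$ in genus $g$. Ma and Wang [MW] disproved the conjecture using quasimorphisms on the mapping class group that vanish on a handlebody group. Their functions are attached to splittings of one fixed genus and give no bound on $S_D$. They asked for examples with topological meaning. Their model was the link signature, which is a quasimorphism on every braid group [GG].

The classical lower bound for $S_D(M)$ is the *weight* of $\pi_1M$, its least number of normal generators. Homology spheres with $S_D\ge2$ were found by Gordon and Luecke [GL] and by Auckly [Au]. Hom, Karakurt and Lidman [HKL] found irreducible ones of genus two and weight one; see also [HW].

The bound $2$ was passed only in 2026. Using Frøyshov's invariant $q_3$ [Fr], Daemi, Liu and Miller Eismeier [DLM] proved that $S_D(\#^nP)=n$, where $P$ is the Poincaré sphere. They also gave hyperbolic homology spheres with $S_D=n$. The manifold $\#^nP$ has Heegaard genus $2n$. To my knowledge, no family of bounded genus, or even of bounded weight, was known to have unbounded Dehn surgery number.

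### New results

Throughout, "homology sphere" means integer homology sphere.

**Theorem A.** *For each $n\ge1$ there is an explicit homology sphere $Y_n$ of Heegaard genus two with*
$$S(Y_n)=S_D(Y_n)=n .$$
*Its fundamental group is normally generated by one element, and it is hyperbolic if $n\ge4$. Every smooth compact oriented 4-manifold $X$ with boundary $Y_n$ has $\dim H_2(X;\mathbb F_2)\ge n$.*

**Theorem B.** *For all $g\ge2$ and $s\ge1$ there are infinitely many hyperbolic homology spheres with Heegaard genus $g$ and $S_D=s$. The same holds with $S$ in place of $S_D$.*

Thus the pairs (Heegaard genus, $S_D$) realized by closed oriented 3-manifolds are exactly $(0,0)$, $(1,1)$, and all $(g,s)$ with $g\ge2$ and $s\ge1$.

The next theorem supplies the analogue of the link signature that Ma and Wang were seeking. If $A$ and $B$ are compact oriented 3-manifolds with boundary a connected surface $\Sigma$, write $Y(A,fB)$ for the result of gluing $A$ to $-B$ by $f\in\mathrm{Mod}(\Sigma)$. Let $b(M)$ be the minimum of $\dim H_2(X;\mathbb F_2)$ over smooth compact oriented $X$ with boundary $M$.

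**Theorem C.** *There is a real-valued invariant $\Lambda$ of closed connected oriented 3-manifolds with the following properties.*

1. *$\Lambda$ is additive under connected sum, changes sign under orientation reversal, and is invariant under $\mathbb F_2$-homology cobordism.*
2. *$|\Lambda(M)|\le S_D(M)$ and $|\Lambda(M)|\le b(M)+\dim H_1(M;\mathbb F_2)$.*
3. *Let $H$ be a handlebody of any genus $g\ge2$, with boundary $\Sigma$. Then $f\mapsto\Lambda(Y(H,fH))$ is a quasimorphism on $\mathrm{Mod}(\Sigma)$ of defect at most $g$. It vanishes on the handlebody group and is unbounded on every term of the Johnson filtration.*
4. *Its homogenization $Q$ satisfies, for all $A$, $B$ and $f$,*
$$\big|\Lambda(Y(A,fB))-\Lambda(Y(A,B))-Q(f)\big|\le4g .$$

For the last theorem, fix a splitting $S^3=Y(H_\alpha,H_\beta)$ of genus $g\ge2$. Let $\Gamma\le\mathrm{Mod}(\Sigma)$ contain a finite-index subgroup of some term of the Johnson filtration. Let $\mu$ be a probability measure whose support generates $\Gamma$ as a semigroup, and let $w_n$ be a product of $n$ independent $\mu$-random elements. Taking $\Gamma=\mathrm{Mod}(\Sigma)$ gives the Dunfield–Thurston model [DT]. Taking the Torelli group gives random homology spheres.

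**Theorem D.** *Let $M_n$ be either $Y(H_\alpha,w_nH_\beta)$ or the mapping torus of $w_n$. There is a constant $C$ such that, for all $n\ge1$ and $k\ge0$,*
$$\mathbb P\big(S_D(M_n)\le k\ \text{ or }\ b(M_n)\le k\big)\le \frac{C(k+1)}{\sqrt n}.$$
*A random homology sphere has infinite order in the homology cobordism group with probability $1-O(n^{-1/2})$. If $\mu$ is symmetric and finitely supported, then $\mathbb E\,S(M_n)=O(n/\log n)$.*

The main idea is a way to fit $n$ Poincaré spheres into one genus two splitting. Two genus $g$ splittings can be merged by a cobordism with $g$ two-handles. In general this could cost $g$ units of $q_3$, which is more than the one unit that a Poincaré sphere contributes. We choose the handlebodies so that the entire cobordism is definite, with the sign for which nothing is lost.

## 2. Preliminaries

Manifolds are smooth, compact and oriented, and connected unless stated otherwise. Let $d(M,N)$ be the least number of components of a link in $M$ with a Dehn surgery yielding $N$. This is a metric, and $S_D(M)=d(S^3,M)$. Orient $P$ as $(-1)$-surgery on the left-handed trefoil.

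The only gauge theory we use is the following result from the preprint [DLM].

**Theorem 2.1** ([DLM, Theorem 2 and Corollary 1]). *There is an integer invariant $q_3$ of homology spheres such that:*

* *(i) $q_3(-Y)=-q_3(Y)$.*
* *(ii) If $W:Y\to Y'$ is a cobordism and $H_1(W;\mathbb Z)$ has no 2-torsion, then*
$$-b^+(W)\le q_3(Y')-q_3(Y)\le b^-(W).$$
* *(iii) $q_3(Y\#P)=q_3(Y)+1$.*
* *(iv) $|q_3(Y)|\le S_D(Y)$.*

Fix a closed oriented surface $\Sigma$ of genus $g$. A *$\Sigma$-manifold* is a 3-manifold $A$ with an orientation-preserving identification $\partial A\to\Sigma$. Composing this identification with $f\in\mathrm{Mod}(\Sigma)$ defines $fA$. Put
$$Y(A,B)=A\cup(\Sigma\times I)\cup(-B),$$
where $I$ is an interval and $A$ is at the bottom. Then
$$Y(fA,fB)=Y(A,B),\qquad Y(B,A)=-Y(A,B).$$

A *cut system* $\gamma$ is a set of $g$ disjoint simple closed curves in $\Sigma$ with connected complement. It determines a handlebody $H_\gamma$ in which these curves bound discs, and $fH_\gamma=H_{f(\gamma)}$.

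A curve in a level $\Sigma\times\{t\}$ has a *surface framing*. Let $t_c$ be the Dehn twist about $c$. We fix its handedness so that surgery on a level copy of $c$, with coefficient $-1$ relative to the surface framing, turns $Y(A,B)$ into $Y(A,t_cB)$. Such surgeries on $c_1,\dots,c_n$, placed at increasing levels, give $Y(A,t_{c_1}\cdots t_{c_n}B)$.

The next lemma is the standard surgery description of the cobordism of a Heegaard triple.

**Lemma 2.2.** *Surgery with the surface framing on a level copy of a cut system $\gamma$ turns $Y(A,B)$ into*
$$Y(A,H_\gamma)\,\#\,Y(H_\gamma,B).$$
*The same surgery in a fibre turns the mapping torus of $f$ into $Y(H_\gamma,f^{\pm1}H_\gamma)\#(S^1\times S^2)$. The sign depends only on the convention for mapping tori.*

*Proof.* For each curve of $\gamma$, the level surface meets the boundary of a tubular neighbourhood in two curves of the surgery slope. These bound disjoint meridian discs in the new solid torus. The discs cut that solid torus into two 2-handles, one attached to each side of the surface.

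The $2g$ discs cap off the planar surface $\Sigma\setminus N(\gamma)$ to a sphere. Cut the surgered manifold along this sphere and cap with balls. The result is the original manifold cut along the surface and capped on both sides with $H_\gamma$. Both statements follow. ∎

The *disc set* $D(H)$ of a handlebody is the set of its meridians, viewed in the curve graph of $\Sigma$. The *distance* of a splitting $Y(H,H')$ is the distance between $D(H)$ and $D(H')$. For $g\ge2$ we use two known facts.

* **(H)** If the distance is at least $3$, the manifold is hyperbolic ([He] and geometrization).
* **(ST)** If the distance exceeds $2g$, every Heegaard surface of genus at most $g$ is isotopic to the given one [ST].

## 3. The construction

Let $g\ge2$. Choose disjoint one-holed tori $T_1,\dots,T_g\subset\Sigma$ and curves $a_r,b_r\subset T_r$ meeting once. With $\alpha=\{a_r\}$ and $\beta=\{b_r\}$ we have $Y(H_\alpha,H_\beta)=S^3$.

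For $x,y\in H_1(\Sigma)$, let $\ell(x,y)$ be the linking number in this $S^3$ of a copy of $x$ at a lower level with a copy of $y$ at a higher level. The curve $a_r$ bounds a disc below, and $b_r$ bounds a disc above. After orienting the curves suitably,
$$\ell(a_r,\cdot)=0,\qquad \ell(\cdot,b_r)=0,\qquad \ell(b_r,a_{r'})=\delta_{rr'}. \tag{3.1}$$

Let $u$ be the product of one Dehn twist about each $b_r$, with signs chosen so that $u_*[a_r]=[a_r]+[b_r]$. Put $H_i=u^iH_\alpha$. Since $uH_\beta=H_\beta$, we have
$$Y(H_i,H_\beta)=S^3\quad\text{for all } i. \tag{3.2}$$

The curves $a_r$ and $u(a_r)$ lie in $T_r$ and meet once, so $Y(H_0,H_1)=S^3$ as well. **Choose a separating curve $c\subset\Sigma$ that is a left-handed trefoil in $Y(H_0,H_1)$.**

Such a curve exists. If $F$ is the fibre surface of the trefoil, then $\partial(F\times[0,1])$ is a genus two Heegaard surface of $S^3$ on which the trefoil $\partial F\times\{1/2\}$ separates. Stabilize away from the trefoil. By Waldhausen's theorem, all genus $g$ Heegaard surfaces of $S^3$ are isotopic.

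The surface framing of a separating curve is its Seifert framing, so $Y(H_0,t_cH_1)=P$. Put $c_i=u^{i-1}(c)$. Applying $u^{i-1}$ gives
$$Y(H_{i-1},t_{c_i}H_i)=P. \tag{3.3}$$

Finally let $\varphi=t_cu$. Then $\varphi^n=t_{c_1}\cdots t_{c_n}u^n$. Define
$$Y_{g,n}=Y(H_\alpha,\varphi^nH_\beta)=Y(H_\alpha,t_{c_1}\cdots t_{c_n}H_\beta).$$

**Proposition 3.1.** *$Y_{g,n}$ is a homology sphere obtained by integral surgery on an $n$-component link in $S^3$. There is a positive definite cobordism $W:Y_{g,n}\to\#^nP$ consisting of 2-handles.*

*Proof.* Write $S^3=H_\alpha\cup(\Sigma\times[0,n+1])\cup(-H_\beta)$, and consider the disjoint links
$$L=\bigcup_{i=1}^n c_i\times\{i-\tfrac12\},\qquad G=\bigcup_{i=1}^n u^i(\alpha)\times\{i\}.$$
Each component of $L$ bounds a subsurface of its own level. It therefore has linking number zero with every other component of $L\cup G$. The manifold $Y_{g,n}$ is $(-1)$-surgery on every component of $L$, so it is a homology sphere.

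Regard $G$ as a link in $Y_{g,n}$, give it the surface framing, and let $W$ be the trace of this surgery. Apply Lemma 2.2 at the levels $1,\dots,n$. The outgoing end of $W$ is
$$Y(H_0,t_{c_1}H_1)\,\#\cdots\#\,Y(H_{n-1},t_{c_n}H_n)\,\#\,Y(H_n,H_\beta).$$
By (3.2) and (3.3), this is $\#^nP$.

The intersection form of $W$ is the linking matrix of $G$ in $Y_{g,n}$. Each component of $G$ is null-homologous in $S^3\setminus L$, so this matrix can be computed in $S^3$. The component $u^i(a_r)\times\{i\}$ has class $a_r+ib_r$. For $i\le j$, equation (3.1) gives
$$\ell(a_r+ib_r,\ a_{r'}+jb_{r'})=i\,\delta_{rr'}.$$
This includes the diagonal entries, because the surface framing is given by a vertical push-off.

The linking matrix is therefore the direct sum of $g$ copies of $(\min(i,j))_{1\le i,j\le n}$. It is positive definite because
$$\sum_{i,j}\min(i,j)\,x_ix_j=\sum_{k=1}^n(x_k+\dots+x_n)^2 .\qquad∎$$

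**Corollary 3.2.** $q_3(Y_{g,n})=S_D(Y_{g,n})=S(Y_{g,n})=n$.

*Proof.* We have $H_1(W)=0$ and $b^-(W)=0$. Theorem 2.1 gives
$$n=q_3(\#^nP)\le q_3(Y_{g,n})\le S_D(Y_{g,n})\le S(Y_{g,n})\le n.\qquad∎$$

In genus two, a large surgery number forces hyperbolicity.

**Lemma 3.3.** *If $M=Y(H,H')$ is a genus two splitting of distance at most $2$, then $S_D(M)\le3$.*

*Proof.* There are meridians $x$ of $H$ and $y$ of $H'$, and an essential curve $z$ disjoint from both. If $x$ separates, its disc cuts $H$ into two solid tori. Replace $x$ by a meridian of the solid torus on the side not containing $z$. Do the same for $y$. Now $x$ and $y$ are nonseparating.

We can also take $z$ nonseparating and isotopic to neither $x$ nor $y$. If $x$ and $y$ can be made disjoint, choose such a curve in their complement. Otherwise $z$ is isotopic to neither. If it separates, then $x$ and $y$ lie on the same side, and we replace $z$ by a nonseparating curve on the other side.

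Since the genus is two, $\{x,z\}$ and $\{z,y\}$ are now cut systems. The mapping class group acts transitively on ordered cut systems, and $\{a_1,b_2\}$ is a cut system. So there is a diagram $(\alpha',\beta')$ of $S^3$ with $x\in\alpha'$ and $z\in\beta'$.

Two genus two handlebodies with a common nonseparating meridian differ by Dehn surgery on one knot. Indeed, both are obtained by filling the torus boundary of the same compression body. Hence three surgeries,
$$H_{\alpha'}\to H,\qquad H_{\beta'}\to H_{\{z,y\}}\to H',$$
turn $S^3$ into $M$. ∎

**Proof of Theorem A.** Put $Y_n=Y_{2,n}$. Corollary 3.2 gives the surgery numbers. The genus is exactly two, since $S^3$ is the only homology sphere of smaller genus.

The group $\pi_1Y_n$ is perfect and has two generators. Killing one generator leaves a perfect cyclic group, which is trivial. For $n\ge4$, Lemma 3.3 and (H) show that $Y_n$ is hyperbolic. The bound on $H_2(X;\mathbb F_2)$ follows from Theorem C(2) and equation (5.3) below. ∎

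## 4. All pairs of genus and surgery number

In this section $\operatorname{dist}$ denotes distance in the curve graph, and
$$(x|y)_e=\tfrac12\big(\operatorname{dist}(e,x)+\operatorname{dist}(e,y)-\operatorname{dist}(x,y)\big).$$
We use the following results.

* The curve graph is hyperbolic [MM1]. So there is $\delta\ge0$ with $(x|z)_e\ge\min\{(x|y)_e,(y|z)_e\}-\delta$ for all vertices.
* There is $N$ such that, whenever $y$ crosses $e$ essentially, every geodesic from $y$ to $t_e^Ny$ passes within distance $1$ of $e$. This is the bounded geodesic image theorem for annuli [MM2]. In particular $(y|t_e^Ny)_e\le1$.
* Disc sets are quasiconvex [MM3].
* The curve graph still has infinite diameter after all disc sets are coned off [MS].

Twisting about a distant curve is a well-known way to raise the distance of a splitting. We need a version with a single twist.

**Lemma 4.1.** *Let $E$ be a finite union of disc sets and let $R>0$. There is a separating curve $e$ with $\operatorname{dist}(E,t_eE)>R$.*

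*Proof.* A finite union of quasiconvex sets in a hyperbolic space is quasiconvex. So there is $K\ge0$ with $(x|y)_e\ge\operatorname{dist}(e,E)-K$ for all $x,y\in E$ and all curves $e$.

Suppose $\rho=\operatorname{dist}(e,E)\ge2$. Take $x,y\in E$ and put $r=\operatorname{dist}(x,t_ey)$. Since $t_e$ fixes $e$, we have $(x|t_ey)_e\ge\rho-r/2$. Hence
$$(y|t_ey)_e\ge\rho-K-r/2-\delta .$$
The same bound holds for each $(t_e^iy\,|\,t_e^{i+1}y)_e$. Applying hyperbolicity $N-1$ more times gives
$$1\ge(y|t_e^Ny)_e\ge\rho-K-r/2-N\delta .$$
Thus $\operatorname{dist}(E,t_eE)\ge2(\rho-K-N\delta-1)$.

The set $E$ is bounded in the coned-off graph, so $\rho$ can be made arbitrarily large. Every curve is within distance $1$ of a separating curve, so $e$ can be chosen separating. ∎

**Proof of Theorem B.** Fix $R>2g$ and take the curves $c_1,\dots,c_{s+1}$ of Section 3. For $0\le j\le s+1$ put $B_j=t_{c_1}\cdots t_{c_j}H_\beta$. Apply Lemma 4.1 to $E=D(H_\alpha)\cup\bigcup_jD(B_j)$, and set
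$$Z_j=Y(H_\alpha,t_eB_j).$$
All the twists are about separating curves, so each $Z_j$ is a homology sphere. Each of these splittings has distance greater than $R$. By (H) and (ST), each $Z_j$ is hyperbolic and has Heegaard genus $g$.

The manifold $Z_0$ is integral surgery on a knot and is not $S^3$, so $S_D(Z_0)=1$. The manifold $Z_{s+1}$ differs from $Y_{g,s+1}$ by integral surgery on a knot, so $S_D(Z_{s+1})\ge s$. Consecutive $Z_j$ also differ by integral surgery on a knot, so their surgery numbers differ by at most one. Hence $S_D(Z_j)=s$ for some $j$. The same argument applies to $S$.

By (ST), the distance of each of these splittings is an invariant of the manifold. Letting $R\to\infty$ gives infinitely many examples. ∎

## 5. A 3-manifold invariant that is a quasimorphism

It is not known whether $q_3$ is additive, and it is not defined for all 3-manifolds. We deal with both problems by a Hahn–Banach argument.

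### 5.1 A cost for cobordisms

Call a cobordism $W:M\to N$ *admissible* if
$$H_1(W,M;\mathbb F_2)=H_1(W,N;\mathbb F_2)=0 .$$
Cobordisms made of 2-handles are admissible, and so are composites of admissible cobordisms.

If $W$ is admissible, duality shows that $H_*(W,M;\mathbb F_2)$ is concentrated in degree $2$. The same then holds over $\mathbb Q$. Classes coming from $M$ lie in the radical of the intersection form, so
$$\chi(W)=\dim H_2(W,M;\mathbb Q)\ge b^+(W)+b^-(W)\ge|\sigma(W)| . \tag{5.1}$$
Define the *cost* of $W$ to be $\frac12(\chi(W)-\sigma(W))\ge0$. Let $p(M,N)$ be the least cost of an admissible cobordism $M\to N$.

**Lemma 5.1.**

* *(a) $p(M,M)=0$ and $p(M,M'')\le p(M,M')+p(M',M'')$.*
* *(b) $p(M\#Z,N\#Z)\le p(M,N)$.*
* *(c) $p(-N,-M)=p(M,N)$.*
* *(d) $p(M,N)\le d(M,N)$. In particular $p$ is finite.*
* *(e) $q_3(Y')-q_3(Y)\le p(Y,Y')$ for homology spheres $Y,Y'$.*

*Proof.* (a) A product has cost zero. Euler characteristic and signature are additive under gluing along a closed 3-manifold.

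(b) Remove a neighbourhood of an arc joining the two ends of $W$, and glue in $(Z\setminus B^3)\times[0,1]$. This changes neither the signature nor the homology relative to either end.

(c) The same oriented manifold $W$ is a cobordism $-N\to-M$.

(d) We argue as in [DLM, Corollary 1]. By (a), it suffices to treat Dehn surgery on one knot. Choose a framing and write the coefficient as
$$k_0-\cfrac1{k_1-\cfrac1{\ddots-\cfrac1{k_m}}},\qquad k_i\in\mathbb Z,\quad k_1,\dots,k_m\ge2 .$$
The surgery equals integral surgery on the knot together with a chain of $m$ unknots framed $k_1,\dots,k_m$. The trace has $\chi=m+1$, and the chain spans a positive definite subspace of rank $m$. By (5.1), $\sigma\ge m-1$. So the cost is at most $1$.

(e) An admissible cobordism between homology spheres has $H_1(W;\mathbb F_2)=0$ and $\chi=b^++b^-$. Its cost is $b^-(W)$, and Theorem 2.1(ii) applies. ∎

### 5.2 Construction of $\Lambda$

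Let $\mathcal M$ be the commutative monoid of closed oriented 3-manifolds under connected sum. Let $\mathcal A$ be the set of homology spheres $U$ such that $q_3(U\#Z)=q_3(U)+q_3(Z)$ for every homology sphere $Z$. It is a submonoid, it is closed under orientation reversal, and it contains $P$ by Theorem 2.1(iii).

**Proposition 5.2.** *There is an additive function $\Lambda:\mathcal M\to\mathbb R$ that agrees with $q_3$ on $\mathcal A$, satisfies $\Lambda(-M)=-\Lambda(M)$, and obeys*
$$\Lambda(N)-\Lambda(M)\le p(M,N). \tag{5.2}$$

*Proof.* Put
$$F(M)=\inf_{U,V\in\mathcal A}\big\{q_3(U)-q_3(V)+p(U,M\#V)\big\}.$$
By Lemma 5.1(a), (b) and (e),
$$q_3(V)-q_3(U)\le p(U,V)\le p(U,M\#V)+p(M,S^3).$$
So $F(M)\ge-p(M,S^3)$, and $F$ is finite. By (a) and (b),
$$F(N)-F(M)\le p(M,N).$$
For $T\in\mathcal A$ we also have
$$F(M\#T)=F(M)+q_3(T).$$
To get "$\ge$", use the pair $(U,V\#T)$ in the infimum defining $F(M)$. To get "$\le$", use the pair $(U\#T,V)$ in the infimum defining $F(M\#T)$, and apply (b).

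Every commutative monoid is amenable. Choose a translation-invariant mean $\mathfrak m$ on the bounded functions on $\mathcal M$, and put
$$\Lambda_1(M)=\mathfrak m\big(Z\mapsto F(M\#Z)-F(Z)\big).$$
The function being averaged lies between $-p(M,S^3)$ and $p(S^3,M)$, so this is defined. The identity
$$F(M\#N\#Z)-F(Z)=\big[F(M\#N\#Z)-F(N\#Z)\big]+\big[F(N\#Z)-F(Z)\big]$$
and the invariance of $\mathfrak m$ show that $\Lambda_1$ is additive. The properties of $F$ show that $\Lambda_1$ satisfies (5.2) and equals $q_3$ on $\mathcal A$.

By Lemma 5.1(c) and Theorem 2.1(i), the function $M\mapsto-\Lambda_1(-M)$ has these three properties too. Set $\Lambda(M)=\frac12\big(\Lambda_1(M)-\Lambda_1(-M)\big)$. ∎

### 5.3 Proof of Theorem C

**Parts (1) and (2).** An $\mathbb F_2$-homology cobordism is admissible and has cost zero in both directions. With Proposition 5.2, this proves (1).

By (5.2) and Lemma 5.1(d),
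$$|\Lambda(M)-\Lambda(N)|\le d(M,N).$$
In particular $|\Lambda(M)|\le S_D(M)$.

Now let $\partial X=M$, with $X$ connected, and put $\beta_i=\dim H_i(X;\mathbb F_2)$. Perform surgery on $\beta_1$ loops that generate $H_1(X;\mathbb F_2)$, and remove a ball. This gives an admissible cobordism $W:S^3\to M$ with
$$\chi(W)=\chi(X)+2\beta_1-1=\beta_1+\beta_2-\beta_3 .$$
By duality and the exact sequence of the pair,
$$\beta_3=\dim H_1(X,M;\mathbb F_2)\ge\beta_1-\dim H_1(M;\mathbb F_2).$$
By (5.1), the cost of $W$ is at most $\chi(W)$. Hence $\Lambda(M)\le\beta_2+\dim H_1(M;\mathbb F_2)$. Reversing orientations completes the proof of (2).

The cobordism of Proposition 3.1 has cost zero. Therefore $n=\Lambda(\#^nP)\le\Lambda(Y_{g,n})\le S_D(Y_{g,n})$, and so
$$\Lambda(Y_{g,n})=n. \tag{5.3}$$

**Parts (3) and (4).** Lemma 2.2 gives, for all $\Sigma$-manifolds $A,B$ and every handlebody $H$,
$$\big|\Lambda(Y(A,B))-\Lambda(Y(A,H))-\Lambda(Y(H,B))\big|\le g. \tag{5.4}$$
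Put $h(f)=\Lambda(Y(H,fH))$. Apply (5.4) to $Y(H,ff'H)$, with $fH$ as the middle handlebody. This gives
$$|h(ff')-h(f)-h(f')|\le g .$$
This step parallels Brandenbursky's argument for braids [Br]. If $fH=H$, then $h(f)=0$, because $Y(H,H)=-Y(H,H)$.

Let $Q(f)=\lim h(f^n)/n$. By standard facts [Ca, §2.2], $Q$ is a homogeneous, conjugation-invariant quasimorphism with $|Q-h|\le g$. Applying (5.4) twice, with middle handlebodies $H$ and $fH$, gives
$$\big|\Lambda(Y(A,fB))-\Lambda(Y(A,H))-h(f)-\Lambda(Y(H,B))\big|\le2g .$$
Combining this with (5.4) and $|Q-h|\le g$ proves (4).

Apply (4) to the powers of $f$. It shows that $Q$ does not depend on $H$. Every Dehn twist extends over some handlebody, so $Q$ vanishes on Dehn twists. On the other hand, (4) and (5.3) give
$$Q(\varphi)=1,\qquad Q(t_{c_1}\cdots t_{c_n})\ge n-4g .$$
So $Q$ is nonzero on the group $\mathcal K$ generated by separating twists.

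Let $\mathcal J$ be a term of the Johnson filtration. It is normal, and $\mathcal K/(\mathcal K\cap\mathcal J)$ is nilpotent. If $Q$ vanished on $\mathcal J$, it would descend to a homogeneous quasimorphism on this quotient. Homogeneous quasimorphisms on amenable groups are homomorphisms [Ca]. Since $Q$ vanishes on the generators of $\mathcal K$, it would vanish on $\mathcal K$, a contradiction. So $Q$, and hence $h$, is unbounded on $\mathcal J$. ∎

### 5.4 Two consequences

The definition of $Q$ and the proof of (4) work in every genus. The resulting quasimorphisms are compatible across genera.

**Corollary 5.3.** *$Q$ is a bordism invariant of surface diffeomorphisms. That is, suppose $f_i\in\mathrm{Mod}(\Sigma_i)$ and $f_1\sqcup\dots\sqcup f_k$ extends to a diffeomorphism of a 3-manifold $Z$ with oriented boundary $\Sigma_1\sqcup\dots\sqcup\Sigma_k$. Then $\sum_i Q(f_i)=0$.*

*Proof.* Cap off each $\Sigma_i$ with a handlebody. Regluing all the caps by the maps $f_i^n$ does not change the closed manifold. Apply Theorem C(4) to one cap at a time. This gives $|n\sum_i Q(f_i)|\le4\sum_i\operatorname{genus}(\Sigma_i)$ for every $n$. ∎

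Batson [Ba] showed that the nonorientable four-genus of knots is unbounded, using torus knots of growing bridge number. Three bridges suffice.

**Corollary 5.4.** *For each $n\ge 1$ there is a 3-bridge knot such that every smooth connected surface $F\subset B^4$ bounding it, orientable or not, has $b_1(F)\ge n$.*

*Proof.* The genus two homology sphere $Y_n$ is the double branched cover of a 3-bridge knot [BH]. The double cover $X$ of $B^4$ branched along $F$ has $\dim H_2(X;\mathbb F_2)=b_1(F)$ (see [GiL]). Apply Theorem A. ∎

## 6. Random 3-manifolds

Björklund and Hartnick [BjH] proved a central limit theorem for quasimorphisms. We need a uniform bound on small intervals, which Erdős's antichain method [Er] gives without any moment assumption.

**Lemma 6.1.** *Let $Q$ be a nonzero homogeneous quasimorphism on a countable group $\Gamma$. Suppose the support of $\mu$ generates $\Gamma$ as a semigroup. Then there is $C_1$ such that*
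$$\mathbb P\big(Q(w_n)\in[x,x+1)\big)\le C_1/\sqrt n\quad\text{for all }x\in\mathbb R,\ n\ge1.$$

*Proof.* Let $D$ be the defect of $Q$, and choose $f$ with $Q(f)>0$. Write $f$ as a product of $r\ge1$ elements of the support, and the identity as a product of $t\ge1$ such elements. For large $j$, the element $a=f^{jt}$ has $Q(a)\ge D+1$. Both $a$ and $1$ are products of exactly $m=jrt$ elements of the support. Hence
$$\mu^{*m}=\theta\cdot\tfrac12(\delta_a+\delta_1)+(1-\theta)\nu$$
for some $\theta\in(0,1)$ and some probability measure $\nu$.

Split $w_n$ into $\lfloor n/m\rfloor$ blocks of length $m$ and a remainder. Sample the blocks independently as follows. With probability $\theta$ a block is *active*, and a fair coin sets it equal to $a$ or $1$. Otherwise it is drawn from $\nu$.

Condition on everything except the coins, and let $K$ be the number of active blocks. Then $w_n$ is a function of a uniformly random subset of the active blocks, namely those set equal to $a$. For any $v,v'\in\Gamma$, conjugation invariance gives
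$$Q(vav')=Q(av'v)\ge Q(a)+Q(v'v)-D\ge Q(vv')+1 .$$
So enlarging the subset raises $Q(w_n)$ by at least $1$. The subsets with $Q(w_n)\in[x,x+1)$ therefore form an antichain. By Sperner's theorem, their conditional probability is at most
$$2^{-K}\binom K{\lfloor K/2\rfloor}\le(K+1)^{-1/2}.$$
Finally, $K$ is binomial with parameters $\lfloor n/m\rfloor$ and $\theta$, so
$$\mathbb E\,(K+1)^{-1/2}\le\Big(\mathbb E\,\frac1{K+1}\Big)^{1/2}\le\Big(\frac1{\theta(\lfloor n/m\rfloor+1)}\Big)^{1/2}\le\sqrt{\frac m{\theta n}} .\qquad∎$$

**Proof of Theorem D.** *Lower bounds.* By Theorem C(3) and homogeneity, $Q$ is nonzero on $\Gamma$. In both models,
$$|Q(w_n)|\le|\Lambda(M_n)|+4g .$$
For Heegaard splittings this is Theorem C(4). For mapping tori it follows from Lemma 2.2, together with $\Lambda(S^1\times S^2)=0$ and $|Q-h|\le g$.

In both models we also have $\dim H_1(M_n;\mathbb F_2)\le2g+1$. By Theorem C(2), either of the conditions $S_D(M_n)\le k$ and $b(M_n)\le k$ implies $|Q(w_n)|\le k+6g+1$. Lemma 6.1 gives the stated estimate.

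A homology sphere of finite order in the homology cobordism group has $\Lambda=0$. For $M_n$ this forces $|Q(w_n)|\le4g$, which has probability $O(n^{-1/2})$.

*Upper bound.* We cancel blocks against their inverses, as Calegari and Maher do for stable commutator length [CM]. Suppose $\mu$ is symmetric and its support has $\kappa\ge2$ elements. Put $N(f)=Y(H_\beta,fH_\beta)$. The number $S$ is subadditive under connected sum, and Lemma 2.2 gives three facts:

* $S(M_n)\le S(N(w_n))+g+1$.
* $N(ff')$ and $N(f)\#N(f')$ differ by integral surgery on a $g$-component link.
* $S(N(f)\#N(f^{-1}))\le S(N(1))+g\le2g$.

By the second fact there is $C_0$ such that $S(N(v))\le C_0l$ whenever $l\ge1$ and $v$ is a product of at most $l$ elements of the support.

For large $n$, let $l=\lfloor\log n/(2\log\kappa)\rfloor$. Split $w_n$ into $m=\lfloor n/l\rfloor$ blocks of length $l$ and a remainder. Match as many blocks as possible in mutually inverse pairs, and let $U$ be the number of unmatched blocks. Separating the blocks into connected summands takes at most $gm$ surgeries. The matched pairs account for at most $gm$ more. Thus
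$$S(N(w_n))\le2gm+C_0l\,(U+1).$$

Let $m_v$ be the number of blocks equal to $v$. There are at most $\kappa^l\le\sqrt n$ possible values of $v$. A value with $v=v^{-1}$ leaves at most one unmatched block. For any other value, symmetry of $\mu$ gives $\mathbb E(m_v-m_{v^{-1}})^2=2m\,\mu^{*l}(v)$. By Cauchy–Schwarz,
$$\mathbb E\,U\le\kappa^l+\sum_v\sqrt{2m\,\mu^{*l}(v)}\le\kappa^l+\sqrt{2m\kappa^l}=O(n^{3/4}).$$
Hence $\mathbb E\,S(M_n)=O(n/\log n)$. ∎

## 7. What remains open

The invariant $\Lambda$ depends on a choice of invariant mean. If $q_3$ is additive, then $\Lambda=q_3$ on all homology spheres, by Proposition 5.2. We do not know whether infinitely many linearly independent quasimorphisms arise from invariants as in Theorem C.

For symmetric finitely supported random walks, Theorem D places the typical surgery number between orders $\sqrt n$ and $n/\log n$. We do not determine the exact order.
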